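# The exact limits of estimating the unseen: disclosure risk, species, support size and entropy

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the minimax risk of estimating disclosure risk and of predicting the number of unseen species. We find its exact order for every sampling fraction below 1/2, and its leading constant whenever the sampling fraction tends to zero. We also find the leading constants in the sample complexity of support size estimation and in the minimax risk of entropy estimation. These results have a common source. At the critical scale, a sample determines one band of the cosine transform of the square-root probabilities, and asymptotically nothing else.

## 1. Introduction

Let $P=(p_j)$ be an unknown distribution on $\mathbb N$. Unless a fixed sample size is specified, we observe independent counts $N_j\sim\mathrm{Poi}(np_j)$. The rest of the population has independent counts $N_j'\sim\mathrm{Poi}(\lambda np_j)$, so the sampling fraction is $1/(1+\lambda)$. Put
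$$\tau_1=\sum_j 1\{N_j=1,N_j'=0\},\qquad \tau_2=\sum_j\frac{1\{N_j=1\}}{1+N_j'},\qquad U=\sum_j1\{N_j=0,N_j'>0\}.$$
The first two are the standard measures of disclosure risk: the number of sample uniques that are population uniques, and the expected number of correct matches of sample uniques. The third is the number of unseen species [2, 3]. For a target $Z$, write
$$\mathcal R(Z)=\inf_{\hat Z}\sup_P\mathbb E(\hat Z-Z)^2 .$$
All logarithms are natural.

### Best previous results

**Disclosure risk.** Camerlenghi, Favaro, Naulet and Panero [1] showed that $\tau_1/n$ can be estimated consistently exactly when $\lambda=o(\log n)$. For large $\lambda$, their bounds on $\mathcal R(\tau_1/n)$ are roughly $n^{-e^2/\lambda}$ from below and $n^{-1.09/\lambda}$ from above.

**Unseen species.** Orlitsky, Suresh and Wu [4] found the horizon $\lambda\asymp\log n$. For fixed $\lambda>1$, Polyanskiy and Wu [5] proved that $\mathcal R(U/\lambda n)$ is $n^{-2/(1+\lambda)}$ up to logarithmic factors. After Eriksson's improvement [6], the missing factor was known to lie between $(\log n)^{-4}$ and $(\log n)^{-2+1/(1+\lambda)}$. (The lower bound is that of [5], with a misprint corrected as in [6].)

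**Support size.** Suppose all nonzero masses are at least $1/k$. Let $n^*(k,\epsilon)$ be the least number of independent draws from which the support size can be estimated with error less than $\epsilon k$, with probability at least $0.9$. Improving on Valiant and Valiant [7], Wu and Yang [8] proved that $n^*\asymp \frac{k}{\log k}\log^2\frac1\epsilon$. Their asymptotic lower and upper constants are $1/(2e^2)$ and $1/2.494$.

**Entropy.** On an alphabet of size $k$, the minimax squared error has order $(k/(n\log k))^2+(\log^2k)/n$ when $n\gtrsim k/\log k$. This is due to Wu and Yang [9] and to Jiao, Venkat, Han and Weissman [10].

To my knowledge, the leading constant was not known in any of these problems.

### New results

Let $C_0$ be the space of continuous functions on $[0,\infty)$ that vanish at infinity. For $f\in C_0$ and $T>0$, define
$$E_T(f)=\inf_\phi\ \sup_{x\ge0}\Big|f(x)-\int_{[0,T]}\cos(2t\sqrt x)\,\phi(dt)\Big|,$$
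where $\phi$ ranges over finite signed measures. This is the error of best band-limited approximation to $r\mapsto f(r^2)$. Put
$$A_1(a)=E_{\sqrt a}(e^{-x}),\qquad A_2(a)=E_{\sqrt a}\Big(\frac{1-e^{-x}}x\Big).$$

**Theorem 1 (disclosure risk and unseen species).** Fix $\lambda_0>1$ and put $a=\log(n/\log n)/(1+\lambda)$. Uniformly over $\lambda\ge\lambda_0$ and large $n$,
$$\mathcal R(\tau_1/n)\asymp A_1(a)^2,\qquad \mathcal R(\tau_2/n)\asymp\mathcal R(U/\lambda n)\asymp A_2(a)^2 .$$
If $n\to\infty$ and $\lambda\to\infty$, at any relative speed, each $\asymp$ can be replaced by $\sim$.

The functions $A_i$ are positive and continuous, with $A_i(0+)=1/2$. As $a\to\infty$,
$$A_1(a)\sim\frac{e^{-a}}{2\sqrt{\pi a}},\qquad A_2(a)\sim\frac{e^{-a}}{2\sqrt\pi\,a^{3/2}} .$$

In particular, for $1\ll\lambda\ll\log n$,
$$\mathcal R\Big(\frac{\tau_1}n\Big)\sim\frac1{4\pi}\,\frac{\lambda}{\log n}\Big(\frac{\log n}n\Big)^{\frac2{1+\lambda}},\qquad \mathcal R\Big(\frac U{\lambda n}\Big)\sim\frac1{4\pi}\Big(\frac{\lambda}{\log n}\Big)^3\Big(\frac{\log n}n\Big)^{\frac2{1+\lambda}}.$$
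For fixed $\lambda>1$ these expressions give the exact order, which closes the logarithmic gap in the species problem. The leading constant for fixed $\lambda$ is not determined here.

**Theorem 2 (support size).** Let $k\to\infty$, with $\limsup\epsilon<1/2$ and $\log(1/\epsilon)=o(\log k)$. Then
$$n^*(k,\epsilon)\sim\frac{k}{4\log k}\,\log^2\frac1{2\epsilon}.$$

**Theorem 3 (entropy).** Let $f_*(x)=\int_1^\infty t^{-3}\cos(2t\sqrt x)\,dt$ and $\beta=E_1(f_*)$. Then $\beta>0$. If $k\to\infty$ and $n\log k/k\to\infty$, then
$$\inf_{\hat H}\ \sup_{P\text{ on }\{1,\dots,k\}}\mathbb E\big(\hat H-H(P)\big)^2\ \sim\ \Big(\frac{\beta k}{n\log k}\Big)^2+\frac{\log^2k}{4n},$$
where $H(P)=-\sum p_j\log p_j$. The sample size may be fixed or Poisson.

By (14) below, $\beta$ is the band-limited counterpart of Ibragimov's constant for polynomial approximation of $x\log x$ on $[0,1]$. That constant is numerically about $0.227$ [10]. No proof uses this value.

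The last theorem covers all continuous symmetric properties at once. Let $\mathcal M$ be the compact space of probability measures on $[0,\infty]$, with the weak topology. Write $\mu\sim_a\mu'$ if
$$\int_{[0,\infty)}\cos(2t\sqrt u)\,(\mu-\mu')(du)=0\qquad\text{for }0\le t\le\sqrt a .$$
For continuous $F:\mathcal M\to\mathbb R$, put $r_a(F)=\frac12\sup\{F(\mu)-F(\mu'):\mu\sim_a\mu'\}$.

**Theorem 4 (what a sample determines).** Let $n\to\infty$ with $n\log n/m\to a\in(0,\infty)$, and put $\mu_P=\sum_jp_j\delta_{mp_j}$.

1. If $\mu_+\sim_a\mu_-$, there are random distributions $P_\pm$ such that $\mu_{P_\pm}\to\mu_\pm$ in probability, while the total variation distance between the two marginal laws of the sample tends to $0$.
2. There are confidence sets $\mathcal C_n\subset\mathcal M$ with $\inf_P\mathbb P(\mu_P\in\mathcal C_n)\to1$, on which every continuous $F$ has oscillation at most $2r_a(F)+o(1)$.
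3. For every continuous $F$, $\mathcal R(F(\mu_P))\to r_a(F)^2$. If $F(\mu)=\int f\,d\mu$ with $f\in C_0$, then $r_a(F)=E_{\sqrt a}(f)$.

### Method and credit

The polynomial method chooses a degree and an approximation interval, and loses constants in both choices. We use a single bandwidth instead. One Hermite identity then gives both the estimators and the least favourable priors, at the same threshold.

Several ingredients come from earlier work. The duality between approximation and pairs of priors goes back to [11]. Size-biased and approximately normalised priors are from [8, 9]. Hermite or Laguerre polynomials appear in related roles in [5, 7, 12]. Sharp constants governed by bias are known in Gaussian deconvolution [13]. The exact case of Lemma 5 is classical [14].

Below, $C$ and $c$ denote positive constants that may change from line to line. We write $\pi_l(x)=e^{-x}x^l/l!$ and $\nabla h(l)=h(l+1)-h(l)$. For a signed measure $\nu$, $\nu^\pm$ are its Jordan parts and $\|\nu\|$ is the total mass of $|\nu|$.

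## 2. Band-limited approximation

For a finite signed measure $\nu$ on $[0,\infty)$, let $\hat\nu(t)=\int\cos(2t\sqrt x)\,\nu(dx)$. Say that $\nu$ has **gap $T$** if $\hat\nu=0$ on $[0,T]$. Such a measure has total mass zero. If also $\int x\,d|\nu|<\infty$, differentiating twice shows that $x\nu$ has gap $T$.

For $f\in C_0$,
$$E_T(f)=\max\Big\{\int f\,d\nu:\ \|\nu\|\le1,\ \nu\text{ has gap }T\Big\}.\tag{1}$$
The inequality $\ge$ follows from Fubini's theorem. For the converse, apply the Hahn–Banach theorem to the subspace of $C_0$ given by absolutely continuous $\phi$. Its annihilator consists of the measures with gap $T$.

Since $E_T(f)=E_1(f(\cdot/T^2))$, the quantity $E_T(f)$ is continuous in $T$.

Say that $f$ has **spectrum** $\rho\in L^1$ if $f(x)=\int_0^\infty\rho(t)\cos(2t\sqrt x)\,dt$. The seminorm $E_T$ then satisfies $E_T(f)\le\int_T^\infty|\rho|$. Define
$$R(T)=\int_T^\infty\rho,\qquad g_T(x)=\int_0^T\rho(t)\cos(2t\sqrt x)\,dt+\tfrac12R(T)\cos(2T\sqrt x).$$

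**Lemma 5.** Suppose that $R=R(T)\ge0$, $b>0$, and $\int_0^\infty|\rho(T+u)-Rbe^{-bu}|\,du\le\zeta$. Then
$$R/2-\zeta\le E_T(f)\le\|f-g_T\|_\infty\le R/2+\zeta .$$

*Proof.* Replacing the tail of $\rho$ by the exponential changes $f$ by at most $\zeta$ and leaves $g_T$ unchanged. So assume $\zeta=0$. With $r=\sqrt x$,
$$f-g_T=R\,\mathrm{Re}\Big[e^{2iTr}\Big(\frac b{b-2ir}-\frac12\Big)\Big]=\frac R2\cos\vartheta(r),\qquad e^{i\vartheta(r)}=e^{2iTr}\,\frac{b+2ir}{b-2ir}.$$
This gives the upper bound.

For integers $d\ge1$ and $|t|\le T$, the function $e^{id\vartheta(r)}e^{2itr}/(b^2+4r^2)$ is holomorphic and $O(|r|^{-2})$ in the upper half-plane. Its integral over $\mathbb R$ therefore vanishes, as does that of its conjugate.

For odd $q$, $\cos^q\vartheta$ is a linear combination of the functions $e^{\pm id\vartheta}$ with $d\ge1$. Hence the image $\nu_q$ of $\cos^q\vartheta(r)\,(b^2+4r^2)^{-1}dr$ under $r\mapsto r^2$ has gap $T$. Finally, as $q\to\infty$,
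$$\frac{\int f\,d\nu_q}{\|\nu_q\|}=\frac R2\cdot\frac{\int|\cos\vartheta|^{q+1}(b^2+4r^2)^{-1}dr}{\int|\cos\vartheta|^{q}(b^2+4r^2)^{-1}dr}\longrightarrow\frac R2.\qquad\square$$

We also need measures with light tails. Fix a smooth even probability density $\xi$, supported in $[-1,1]$, with nonnegative Fourier transform. Put
$$w_\eta(x)=\int\xi(u)\cos(2\eta u\sqrt x)\,du .$$
Then $0\le w_\eta\le w_\eta(0)=1$, and $w_\eta(x)$ decays faster than any power of $\eta^2x$.

Multiplication by $w_\eta$ replaces $\hat\nu(t)$ by $\int\hat\nu(t+\eta u)\xi(u)\,du$. It therefore turns gap $T+\eta$ into gap $T$. Likewise it replaces a spectrum $\rho$, extended evenly, by $\int\rho(t+\eta u)\xi(u)\,du$. Applying (1) to $fw_\eta$ and multiplying the extremal measure by $w_\eta$ gives the following.

**Lemma 6.** For $f\in C_0$ and $T,\eta>0$, there is a measure $\nu$ with gap $T$ such that
$$\|\nu\|\le1,\qquad\int(1+\eta^2x)^4\,d|\nu|\le C,\qquad\int f\,d\nu=E_{T+\eta}(fw_\eta).$$

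## 3. The Hermite identity

Let $H_l$ be the Hermite polynomials for the weight $e^{-t^2}$. We use their standard properties [15, §5.5]. Define
$$c_l(t)=\frac{H_{2l}(t)}{H_{2l}(0)}=\sum_{d=0}^l\frac{l!}{(l-d)!}\,\frac{(-4t^2)^d}{(2d)!},\qquad\psi_l(t)=e^{-t^2/2}c_l(t).\tag{2}$$
The factorial moments of $N\sim\mathrm{Poi}(x)$ are the powers of $x$. Hence
$$\mathbb E\,c_N(t)=\cos(2t\sqrt x).\tag{3}$$

**Lemma 7.** For all $l\ge0$ and $t\ge0$,
$$|\psi_l'(t)|\le\sqrt{4l+1},\qquad|c_l(t)|\le2(1+t^2)e^{t^2/2},\qquad|c_l(t)|\le e^{2t\sqrt l}.$$

*Proof.* The last bound follows from (2).

Put $Q=4l+1-t^2$. Then $\psi_l''+Q\psi_l=0$, with $\psi_l(0)=1$ and $\psi_l'(0)=0$. The function $J=\psi_l'^2+Q\psi_l^2$ has derivative $-2t\psi_l^2$, so $J\le4l+1$. At a maximum of $|\psi_l'|$ we have $Q\psi_l=0$, and hence $\psi_l'^2=J$. This proves the first bound.

If $t^2\le(4l+1)/2$, the bound on $J$ gives $\psi_l^2\le2$. Otherwise $|\psi_l|\le1+t\sqrt{4l+1}\le1+\sqrt2\,t^2$. $\square$

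Thus frequency $t$ can be estimated at a variance cost of about $e^{t^2}$. The next lemma is the converse. Put $Y=T^2$, and let $\kappa$ be the probability measure with density $3Y^3(Y+x)^{-4}$ on $[0,\infty)$. For any measure $\nu$, write $\nu_l=\int\pi_l\,d\nu$.

**Lemma 8.** Let $Y\ge128$, let $\nu$ have gap $T$, and put $M=\int(1+x/Y)^2\,d|\nu|$. Then
$$\sum_{l\ge0}\Big(1+\frac Y{l+1}\Big)\frac{\nu_l^2}{\kappa_l}\le CM^2e^{-Y}.$$

*Proof.* Assume $M<\infty$. The probability measure $\pi_l(x)\,dx$ has mean $l+1$, so it gives mass at least $1/2$ to $[0,2l+2]$. Therefore $\kappa_l\ge cY^3(Y+l)^{-4}$.

The $c_l$ are orthogonal in $L^2([0,\infty),e^{-t^2}dt)$, with squared norms
$$\gamma_l=\frac{\sqrt\pi}2\,4^l\binom{2l}l^{-1}\asymp\sqrt{l+1}.$$
Rodrigues' formula gives $\int_0^\infty c_l(t)\cos(2t\sqrt x)e^{-t^2}dt=\gamma_l\pi_l(x)$. Integrating against $\nu$, and then using Bessel's inequality, we obtain
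$$\gamma_l\nu_l=\int_T^\infty c_l(t)\hat\nu(t)e^{-t^2}dt,\qquad\sum_l\gamma_l\nu_l^2\le\frac{\|\nu\|^2e^{-Y}}{2T}.\tag{4}$$

The measure $x^2\nu$ has gap $T$ and norm at most $MY^2$, and $(x^2\nu)_{l-2}=l(l-1)\nu_l$. Applying the inequality in (4) to it gives
$$\sum_{l\ge2}l^{9/2}\nu_l^2\le CM^2Y^{7/2}e^{-Y}.$$
For $l>Y/64$, the coefficient of $\nu_l^2$ in the lemma is at most $Cl^4/Y^3\le Cl^{9/2}/Y^{7/2}$. These terms therefore satisfy the required bound.

For $l\le Y/64$ and $t\ge T$, Lemma 7 gives $|c_l(t)|\le e^{t^2/4}$. By (4), $|\nu_l|\le CMe^{-3Y/4}$. These terms contribute at most $CM^2Y^3e^{-3Y/2}$. $\square$

## 4. Indistinguishable populations

If $\nu$ has gap $T$, $\|\nu\|\le1$ and $0<\delta<1$, then
$$\mu_\pm=2(1-\delta)\nu^\pm+\big(1-(1-\delta)\|\nu\|\big)\kappa\tag{5}$$
are probability measures. They dominate $\delta\kappa$, and their difference is $2(1-\delta)\nu$.

We will use the following consequence of the subadditivity of squared Hellinger distance:
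$$\mathrm{TV}\big(q_+^{\otimes K},q_-^{\otimes K}\big)^2\le K\sum_l\frac{(q_+(l)-q_-(l))^2}{q_+(l)+q_-(l)}.\tag{6}$$

**Proposition 9.** Let $n\to\infty$; all objects may depend on $n$. Suppose $Y=T^2\asymp\log n$ and $1/n\le z\le\log n$. Let $\mu_\pm\ge\delta\kappa$ be probability measures with means $O(\log n)$. Suppose $\nu=\mu_+-\mu_-$ has gap $T$, and define $M$ as in Lemma 8. Then there are random distributions $P_\pm$ with the following properties.

(a) For sample size $n$ or $\mathrm{Poi}(n)$, the two marginal laws of the sample are at total variation distance at most
$$CM\sqrt{ne^{-Y}/(\delta Y)}+o(1).$$

(b) All nonzero masses are at least $(1-o_{\mathbb P}(1))z/n$.

(c) If $|f(x)|+|xf'(x)|=O(1)$ on $[z/2,\infty)$, then
$$\sum_{j:\,p_j>0}p_jf(np_j)=\int f(x+z)\,\mu_\pm(dx)+O_{\mathbb P}(n^{-1/2}\log n).$$

*Proof.* Let a tilde denote translation of a measure by $z$. Put $n'=n+\sqrt n\log n$ and $K=\lceil n^3\rceil$. Draw $x_1,\dots,x_K$ independently from the law that equals $\frac{n'}{Kx}\tilde\mu_\pm(dx)$ on $[z,\infty)$ and has its remaining mass at $0$. Set $\Sigma=\sum x_j$ and $p_j=x_j/\Sigma$, with any convention if $\Sigma=0$.

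The sum $\sum x_jf(x_j)$ has mean $n'\int f\,d\tilde\mu_\pm$. Its variance is at most $n'\int xf^2\,d\tilde\mu_\pm=O(n\log n)$. In particular, $\Sigma=n'+O_{\mathbb P}(\sqrt{n\log n})$, which proves (b). It also proves (c), because $|f(x_jn/\Sigma)-f(x_j)|\le C|\log(n/\Sigma)|$ when $\Sigma\le2n$.

For (a), first take a sample of size $\mathrm{Poi}(\Sigma)$. Marginally, its $K$ counts are independent, with common law satisfying
$$q_\pm(l+1)=\frac{n'\,(\tilde\mu_\pm)_l}{K(l+1)},\qquad1-q_\pm(0)\le\frac{n'}K.$$
By (6), the squared total variation distance is at most
$$\frac{n'^2}K+\frac{n'}{2\delta}\sum_l\frac{\tilde\nu_l^2}{(l+1)\tilde\kappa_l}.$$
Translation convolves the sequences $(\nu_l)$ and $(\kappa_l)$ with $\mathrm{Poi}(z)$. By Cauchy–Schwarz,
$$\tilde\nu_l^2/\tilde\kappa_l\le\sum_{d\le l}\pi_{l-d}(z)\,\nu_d^2/\kappa_d.$$
Since $1/(l+1)$ is decreasing, removing the tildes can only increase the sum. Lemma 8 now gives the bound in (a) for this larger sample.

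Its size is $n+\sqrt n\log n+O_{\mathbb P}(\sqrt{n\log n})$. Listing its observations in random order and keeping the first $n$, or the first $\mathrm{Poi}(n)$, therefore produces the required sample except with probability $o(1)$. $\square$

**Two-point principle.** Suppose the target equals $\theta\pm\Delta+o_{\mathbb P}(\Delta)$ under $P_\pm$, and the sample laws are at total variation distance at most $\delta$. Then every estimator satisfies the following.

- Its maximum mean squared error is at least $(1-\delta-o(1))\Delta^2$.
- For some $P$, it errs by at least $(1-o(1))\Delta$ with probability at least $(1-\delta)/2-o(1)$.

To see this, clip the estimator to $[\theta-2\Delta,\theta+2\Delta]$ and integrate against the minimum of the two sample laws. Any real number has average squared distance at least $\Delta^2$ from the two points $\theta\pm\Delta$, and is at distance at least $\Delta$ from one of them. Both conclusions persist if $P$ is restricted to a class of prior probability $1-o(1)$.

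## 5. Proof of Theorem 4

**Part 1.** By a diagonal argument, the set of pairs for which the conclusion holds is closed. So we may first regularise the pair.

Apply the map $u\mapsto u/(1+\zeta)^2$ to both measures. This increases the gap of their difference to $(1+\zeta)\sqrt a$. Next multiply both by $w_\eta$, where $\eta<\zeta\sqrt a$ and $w_\eta(\infty)=0$. The difference still has a gap, so the two measures lose the same mass. Place that mass at $1/\eta$. Letting $\eta\to0$ and then $\zeta\to0$ recovers the original pair.

We may therefore assume that $\mu_\pm$ live on $[0,\infty)$, have finite second moments, and have a difference with gap $\sqrt{a'}$ for some $a'>a$.

Rescale by $x=un/m$. The gap becomes $T$, where
$$Y=T^2=a'm/n\sim(a'/a)\log n.$$
Mix each measure with $\kappa$, giving $\kappa$ weight $\delta=1/\log n$, and apply Proposition 9 with $z=1/n$. Here $M=O(1)$, so the total variation distance tends to zero.

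Apply (c) to $f(x)=\varphi(mx/n)$, where $\varphi$ is smooth with compact support in $[0,\infty)$. It gives $\int\varphi\,d\mu_{P_\pm}\to\int\varphi\,d\mu_\pm$ in probability. These functions and the constants span a dense subspace of $C[0,\infty]$, which proves Part 1.

**Part 2.** Define
$$\Phi_\mu(t)=\int\frac{1-\cos(2t\sqrt u)}u\,\mu(du).$$
The integrand extends continuously to $[0,\infty]$, so $\Phi_\mu(t)$ is continuous in $\mu$. Also $\Phi_\mu(0)=\Phi_\mu'(0)=0$ and $\Phi_\mu''(t)=4\int_{[0,\infty)}\cos(2t\sqrt u)\,d\mu$. Hence $\mu\sim_a\mu'$ if and only if $\Phi_\mu=\Phi_{\mu'}$ on $[0,\sqrt a]$.

By (3), the statistic
$$\hat\Phi(t)=\frac1m\sum_j\Big(1-c_{N_j}\big(t\sqrt{m/n}\big)\Big)$$
is unbiased for $\Phi_{\mu_P}(t)$. Terms with $N_j=0$ vanish, and $\sum_j\mathbb P(N_j>0)\le n$. Lemma 7 therefore gives
$$\operatorname{Var}\hat\Phi(t)\le Cnm^{-2}(1+t^2m/n)^2e^{t^2m/n}=n^{-1+t^2/a+o(1)}.$$
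For $t^2<a$, this tends to zero uniformly in $P$.

Choose a dense sequence $(t_q)$ in $(0,\sqrt a)$, and put
$$d(\Phi,\Psi)=\sum_q2^{-q}\min\{1,|\Phi(t_q)-\Psi(t_q)|\}.$$
If $\zeta_n\to0$ slowly enough, then $\mathcal C_n=\{\mu:d(\Phi_\mu,\hat\Phi)\le\zeta_n\}$ has uniform coverage tending to one. Any two of its elements satisfy $d(\Phi_\mu,\Phi_{\mu'})\le2\zeta_n$. Every limit point of such pairs satisfies $\mu\sim_a\mu'$, so compactness gives the oscillation bound.

**Part 3.** For the upper bound, use the midpoint of the range of $F$ on $\mathcal C_n$, or $0$ if $\mathcal C_n$ is empty. The lower bound follows from Part 1 and the two-point principle.

For linear $F$, (1) gives $r_a(F)\le E_{\sqrt a}(f)$. Equality holds for the pair $2\nu^\pm+(1-\|\nu\|)\delta_\infty$, where $\nu$ is extremal in (1). $\square$

## 6. Proof of Theorem 1

In this section constants may depend on $\lambda_0$. Put $s=1+\lambda$.

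Each normalised target has variance at most $1/n$ and mean $\sum p_jf(np_j)$. Here $f=f_1$ for $\tau_1/n$, and $f=f_2$ for both $\tau_2/n$ and $U/\lambda n$, where
$$f_1(x)=e^{-sx},\qquad f_2(x)=\frac1\lambda\int_1^se^{-vx}\,dv.$$
Replacing a target by its mean changes $\mathcal R^{1/2}$ by at most $n^{-1/2}$.

### 6.1 Spectra and the functions $A_i$

The spectrum of $e^{-vx}$ is $2(\pi v)^{-1/2}e^{-t^2/v}$. With the substitution $v=s/(1+y)$, the spectra of $f_1$ and $f_2$ are
$$\rho_1(t)=\frac{2e^{-t^2/s}}{\sqrt{\pi s}},\qquad\rho_2(t)=\rho_1(t)\,\frac s\lambda\int_0^\lambda(1+y)^{-3/2}e^{-yt^2/s}\,dy.\tag{7}$$
Both are decreasing. The last integral is $(1+o(1))s/t^2$ as $t^2/s\to\infty$, uniformly in $\lambda\ge1$.

Let $\alpha=T^2/s\to\infty$ and $b=2T/s$. For either spectrum, $\rho(T+u/b)/\rho(T)$ is at most $e^{-u}$ and tends to $e^{-u}$. Dominated convergence gives $\rho(T)\sim bR(T)$, and shows that Lemma 5 applies with $\zeta=o(R(T))$. Thus
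$$E_T(f)\sim\|f-g_T\|_\infty\sim\frac{R(T)}2,\qquad R_1(T)\sim\frac{e^{-\alpha}}{\sqrt{\pi\alpha}},\qquad R_2(T)\sim\frac s\lambda\,\frac{e^{-\alpha}}{\sqrt\pi\,\alpha^{3/2}}.\tag{8}$$

The same calculation for $e^{-x}$ and $\int_0^1e^{-vx}dv$ gives the stated asymptotics of $A_1$ and $A_2$. Since these functions are nonincreasing, they are positive everywhere. Their continuity was shown in Section 2.

Approximation by the constant $1/2$ gives $A_i\le1/2$. Lemma 5 gives $E_T(1/(1+x))=e^{-2T}/2$. The corresponding extremal measures have Jordan parts of mass at most $1/2$. As $T\to0$, their positive parts must therefore tend to $\delta_0/2$, and their negative parts must escape to infinity. Using these measures in (1) proves $A_i(0+)=1/2$.

It suffices to prove the risk statements along sequences for which $a$ has a limit in $[0,\infty]$. Uniformity then follows by taking subsequences. Since $s\ge1+\lambda_0>2$, errors of order $n^{-1/2}\log n$ are $o(A_i(a))$. In particular, we may replace each target by its mean.

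### 6.2 Bounded $a$

Here $s\to\infty$. Put $m=sn$. Then $f_1(u/s)=e^{-u}$, and $f_2(u/s)\to(1-e^{-u})/u$ uniformly. If the limit of $a$ is positive, Theorem 4 gives the result.

If $a\to0$, the constant estimator $1/2$ has risk at most $1/4$. For the lower bound, keep $m$ unchanged and enlarge the sample to size $\tilde n$, where $\tilde n\log\tilde n/m\to a'>0$. This cannot increase the risk, so $\liminf\mathcal R\ge A_i(a')^2$. Now let $a'\to0$.

### 6.3 Lower bound when $a\to\infty$

Put $T_0^2=\log(n/\log n)$. By (8), for every fixed real $D$,
$$R\Big(\sqrt{T_0^2+D}\Big)\sim e^{-D/s}R(T_0).\tag{9}$$

Fix a small $\delta>0$. Let $T^2=T_0^2+D$ and $\eta=\delta/T$, so that $b\eta\le\delta$. Since $\rho$ is decreasing, the spectra of $f$ and $fw_\eta$ differ by at most $\eta\rho(T)$ in $L^1[T+\eta,\infty)$.

For large $n$, Lemma 6 and (8) therefore give a measure $\nu$ with gap $T$, $\|\nu\|\le1$, $M\le C_\delta$, and
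$$\int f\,d\nu\ge E_{T+\eta}(f)-\eta\rho(T)\ge(\tfrac12-2\delta)R(T).$$

Apply (5) and Proposition 9 with $z=1/n$. The total variation distance is at most $C_\delta e^{-D/2}+o(1)$, which is less than $\delta$ for a suitable $D=D(\delta)$. Part (c) applies because $|f|+|xf'|\le2$. The shift by $z$ changes $f$ by at most $s/n$, which is negligible. The two-point principle and (9) give, for large $n$,
$$\mathcal R^{1/2}\ge(1-C\delta)\,e^{-D/s}\,R(T_0)/2.\tag{10}$$

### 6.4 Upper bound when $a\to\infty$

The uniform bound on $c_l$ in Lemma 7 would lose logarithmic factors here. One cancellation removes them.

**Lemma 10.** Let $G$ have total variation $V<\infty$ on $[0,\infty)$, vanish on $[T_*,\infty)$ for some $T_*\ge1$, and satisfy $\int G=0$. Then $h(l)=\int_0^\infty G\psi_l$ satisfies
$$\sqrt{l+1}\,|h(l)|\le C\Big(V+T_*^2\int_0^{T_*}\Big|\int_0^tG\Big|\,dt\Big).$$

*Proof.* For $l\le T_*^2$, write $h(l)=-\int(\int_0^tG)\,\psi_l'(t)\,dt$ and use Lemma 7.

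For $l>T_*^2$, the function $Q=4l+1-t^2$ is monotone and lies in $[3l,5l]$ on $[0,T_*]$. So $G/Q$ has variation at most $CV/l$. Since $\psi_l'(0)=0$,
$$h(l)=-\int(G/Q)\,\psi_l''=\int\psi_l'\,d(G/Q).$$
Lemma 7 again gives the bound. $\square$

Let $T^2=T_0^2-D'$, where $D'>0$ will be chosen below. Write $R=R(T)$ and $\Gamma=Re^{T^2/2}$.

Average the approximants $g_t$ over $t\in[T,T+1/T]$. By (8), the average is within $(\frac12+o(1))R$ of $f$. Its spectrum is
$$\phi_0(t)=\begin{cases}\rho(t),&t\le T,\\ (1-T(t-T))\rho(t)+\frac T2R(t),&T<t\le T+1/T,\\0,&t>T+1/T.\end{cases}$$
On the middle interval, $\phi_0$ is decreasing and at most $CTR$, because $\rho(T)\sim bR$ and $b\le T$.

Put $G_0=\phi_0e^{t^2/2}$. On $[0,T]$, $G_0$ is a mixture of exponentials in $t^2$, so it is log-convex in $t^2$. By (7) and $s\ge1+\lambda_0>2$, we have $G_0(T)/G_0(0)\ge e^{cT^2}$ for large $n$. Consequently,
$$0\le G_0(t)\le G_0(T)e^{-c(T^2-t^2)}\le CT\Gamma e^{-cT(T-t)}\qquad(t\le T).$$
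Log-convexity also shows that $G_0$ has at most two monotone pieces on $[0,T]$. Hence its total variation on $[0,\infty)$ is at most $CT\Gamma$, and $I=\int G_0\le C\Gamma$.

For a fixed $D_1\ge1$, define
$$G=G_0-IT\,1_{[T+D_1/T,\ T+(D_1+1)/T)},\qquad h(l)=\int G\psi_l.$$
Then $\int G=0$ and $\int_0^\infty|\int_0^tG|\,dt\le C_{D_1}\Gamma/T$. Lemma 10 gives
$$(l+1)h(l)^2\le C_{D_1}T^2\Gamma^2.\tag{11}$$

By (3), the function $x\mapsto\mathbb Eh(\mathrm{Poi}(x))$ has spectrum $Ge^{-t^2/2}$. This differs from $\phi_0$ by at most $Ie^{-T^2/2-D_1}\le Ce^{-D_1}R$ in $L^1$. Hence
$$\sup_x|\mathbb Eh(\mathrm{Poi}(x))-f(x)|\le\big(\tfrac12+Ce^{-D_1}+o(1)\big)R.\tag{12}$$

Use the linear estimator $n^{-1}\sum_{j:N_j>0}N_jh(N_j-1)$. For $N\sim\mathrm{Poi}(x)$,
$$\mathbb E[Nh(N-1)]=x\,\mathbb Eh(N),\qquad\mathbb E[N^2h(N-1)^2]=x\,\mathbb E[(N+1)h(N)^2].$$
So its bias is bounded by (12). By (11), its variance is at most $C_{D_1}T^2\Gamma^2/n\le C_{D_1}e^{-D'}R^2$. Choosing $D_1$ and then $D'$ large in terms of $\delta$ gives, for large $n$,
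$$\mathcal R^{1/2}\le(1+\delta)\,e^{D'/s}\,R(T_0)/2.\tag{13}$$

Finally, $R(T_0)/2$ is asymptotic to $A_1(a)$ for $f_1$, and to $(s/\lambda)A_2(a)$ for $f_2$. With $\delta$ fixed, (10) and (13) give the exact order. If $\lambda\to\infty$, then $e^{-D/s}$, $e^{D'/s}$ and $s/\lambda$ all tend to $1$. Letting $\delta\to0$ gives the exact constant. $\square$

## 7. Proof of Theorem 2

Write $S(P)$ for the support size. Put $L=\log(1/(2\epsilon))$, which is bounded away from $0$ and is $o(\log k)$. Fix $\gamma>0$ and let $n\sim\gamma kL^2/(4\log k)$. Then
$$\log n\sim\log k,\qquad\frac c{\log k}\le\frac nk=o(\log k),\qquad2\sqrt{\frac{n\log k}k}\sim\sqrt\gamma\,L.$$
We show that $n$ draws suffice if $\gamma>1$ and do not suffice if $\gamma<1$.

**Upper bound.** Let $\gamma>1$. We may use Poisson sampling, since a fixed sample larger by a suitable factor $1+o(1)$ contains the Poisson sample with probability $1-o(1)$.

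Put $z=n/k$ and $T^2=(1-\delta)\log k$, where $\delta>0$ satisfies $(1-\delta)\gamma>1$. For $x\ge z$ and $r=\sqrt{x-z}$, define
$$B(x)=\mathrm{Re}\Big[e^{2iTr}\Big(1+\frac{i\sin2r}{2\sqrt z}\Big)^2\Big].$$
Then $|B(x)|\le1+r^2/z=x/z$.

Expanding the square expresses $B$ as a real linear combination of the five functions $\cos(2(T+d)\sqrt{x-z})$, $|d|\le2$, with coefficients $O(1+1/z)$. Thus $B$ extends to an entire function of $x$. With $\sigma=\sinh(2\sqrt z)/(2\sqrt z)\ge1$,
$$B(0)=\tfrac12\big[e^{2T\sqrt z}(1+\sigma)^2+e^{-2T\sqrt z}(1-\sigma)^2\big]\ge2e^{2T\sqrt z}.$$

If a bounded sequence $h$ has Poisson transform $g(x)=\sum_l\pi_l(x)h(l)$, then $\nabla h$ has transform $g'$. Therefore $e^{-z\nabla}h$ has transform $g(x-z)$, and its supremum norm is at most $e^{2z}\|h\|_\infty$. By (3) and Lemma 7, $B$ is thus the transform of a sequence $h$ with
$$\|h\|_\infty\le k^{(1-\delta)/2+o(1)},\qquad h(0)=B(0).$$

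Define
$$\hat S=\sum_j\Big(1-\frac{h(N_j)}{B(0)}\Big).$$
Unobserved symbols contribute zero, so this is an estimator. Its absolute bias is at most
$$\sum_{j:\,p_j>0}\frac{|B(np_j)|}{B(0)}\le\frac k2e^{-2T\sqrt z}\le(1-c)\epsilon k$$
for large $k$. Its variance is at most $k^{2-\delta+o(1)}=o(\epsilon^2k^2)$. Chebyshev's inequality completes the upper bound.

**Lower bound.** Let $\gamma<1$. Now put $z=(1+\delta)n/k$ and $T^2=(1+\delta)\log n$.

The function $f(x)=z/(z+x)$ has spectrum $be^{-bt}$, where $b=2\sqrt z$. For $t\ge1$, the spectrum of $fw_1$ is this exponential multiplied by $\int e^{-bu}\xi(u)\,du\ge1$. Lemmas 5 and 6 therefore give a measure $\nu$ with gap $T$, $\|\nu\|\le1$, $M=O(1)$, and
$$\int f\,d\nu\ge\tfrac12e^{-2\sqrt z(T+1)}.$$

Apply (5) and Proposition 9 with this $z$. The total variation distance tends to zero. By (b), all nonzero masses are at least $1/k$ with probability $1-o(1)$.

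Apply (c) to the function $z/x$, for which the sum equals $(1+\delta)S(P)/k$. Up to $o_{\mathbb P}(\epsilon)$, the values of $S(P_\pm)/k$ are two constants. Half their difference is at least
$$\frac{1-\delta}{2(1+\delta)}\exp\big(-(1+\delta+o(1))\sqrt\gamma\,L\big).$$
For small enough $\delta$, this exceeds $(1+\delta)\epsilon$. By the two-point principle, every estimator fails with probability at least $1/2-o(1)$ for some admissible $P$. $\square$

## 8. Proof of Theorem 3

It suffices to treat Poisson sampling. Either sampling model can simulate the other after increasing $n$ by a factor $1+\zeta$, except with probability $e^{-c_\zeta n}$. The resulting loss is at most $e^{-c_\zeta n}\log^2k$, which is negligible.

To see that $\beta>0$, use Fourier inversion to choose a finite measure $\nu$ whose transform $\hat\nu$ on $[0,\infty)$ is a nonzero, nonnegative smooth bump in $(1,2)$. It has gap $1$, and $\int f_*\,d\nu=\int_1^\infty t^{-3}\hat\nu(t)\,dt>0$.

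For an absolute constant $c_*$,
$$x\log x=c_*x-\tfrac12+\int_0^1\frac{\cos(2t\sqrt x)-1+2t^2x}{t^3}\,dt+f_*(x).\tag{14}$$
Indeed, substituting $u=t\sqrt x$ in $\int_0^\infty(\cos(2t\sqrt x)-1+2t^2x1_{t\le1})\,t^{-3}dt$ gives $x\log x$ plus a constant multiple of $x$.

Put $\varrho=k/(n\log k)+(\log k)/\sqrt n$, and fix a small $\zeta>0$.

### 8.1 Upper bound

Let $Y=T^2=(1-\zeta)\log k$. We have
$$f_*(x)=\int_1^Tt^{-3}\cos(2t\sqrt x)\,dt+Y^{-1}f_*(Yx).$$
Rescale a fixed near-best approximant to $f_*$ to handle the last term. This shows that $f_*$ is within $(\beta+\zeta)/Y$ of the cosine transform of a measure on $[0,T]$ of norm $O_\zeta(1)$. By (3) and Lemma 7, that transform has an unbiased estimator $h_1$ with
$$\|h_1\|_\infty\le C_\zeta Yk^{(1-\zeta)/2}.$$

The other terms of (14) have the unbiased estimator
$$h_0(l)=c_*l-\tfrac12+\int_0^1\frac{c_l(t)-1+2t^2l}{t^3}\,dt.$$
The interchange of integral and expectation is justified because the numerator is at most $t^4e^{2\sqrt l}$ in absolute value.

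By (2), $c_{l+1}-c_l=-2t^2+O((l+1)t^4)$ for $t\le(l+1)^{-1/2}$. By (2) and Lemma 7,
$$c_{l+1}(t)-c_l(t)=\frac{t\,c_{l+1}'(t)}{2(l+1)}=O\Big(\frac t{\sqrt{l+1}}\Big)\qquad(t\le1).$$
Splitting the integral at $(l+1)^{-1/2}$ gives
$$\nabla h_0(l)=\log(l+1)+O(1).\tag{15}$$

With $\Lambda=\log(n/\sqrt k)$, define
$$\hat H=\log n-\frac1n\sum_{j=1}^k(h_0+h_1)(N_j)+\frac\Lambda n\Big(\sum_jN_j-n\Big).$$
Its absolute bias is at most $(\beta+\zeta)k/(nY)$. The part involving $h_1$ has standard deviation at most $\sqrt k\,\|h_1\|_\infty/n=o(\varrho)$.

For the remaining part we use the Poisson Poincaré inequality: $\operatorname{Var}h(N)\le x\,\mathbb E(\nabla h(N))^2$ for $N\sim\mathrm{Poi}(x)$. By (15), for $p_j>0$,
$$\nabla h_0(N_j)-\Lambda=\log(p_j\sqrt k)+\log\frac{N_j+1}{np_j}+O(1).$$
Since $\log^2y\le y+1/y$, we have $x\,\mathbb E\log^2((N+1)/x)\le2x+1$. Minkowski's inequality bounds the standard deviation of this part by
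$$\frac1{\sqrt n}\Big(\sum_jp_j\log^2(p_j\sqrt k)\Big)^{1/2}+\frac{C\sqrt{n+k}}n.$$

Now $|\log(p\sqrt k)|\le\frac12\log k+\log_+(1/(kp))$ and $p\log_+^2(1/(kp))\le1/k$. So the last display is at most $(\log k)/(2\sqrt n)+o(\varrho)$. Adding squared bias and variance, and letting $\zeta\to0$, proves the upper bound.

### 8.2 Lower bound

We construct one prior that forces both terms of the risk.

As $\eta\to0$, $E_{1+\eta}(f_*w_\eta)\to\beta$. So Lemma 6 gives a fixed measure $\nu^0$ with gap $1$, norm at most $1$, finite fourth moment, and
$$\beta':=\int f_*\,d\nu^0\ge(1-\zeta)\beta.$$
This measure annihilates $1$ and $x$. By (14), $\int x\log x\,d\nu^0=\beta'$.

Now put $Y=(1+\zeta)\log k$, and let $\nu$ be the image of $\nu^0$ under $x\mapsto x/Y$. It has gap $\sqrt Y$, annihilates $x$, and satisfies $\int x\log x\,d\nu=\beta'/Y$.

Define $\mu_\pm$ by (5) with $\delta=Y^{-5}$. These measures have a common mean $O(1/Y)$, second moments $O(Y^{-2})$, and $\int(x\log x)^2d\mu_\pm=O(1)$.

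**The prior.** Let $k_2=\lfloor k/\log k\rfloor$ and $k_1=k-k_2-1$. Draw a uniform sign $\sigma$, and then draw $x_1,\dots,x_{k_1}$ independently from $\mu_\sigma$. Independently, draw $\omega$ with density $Q^{-1}\cos^2(\pi\omega/(2Q))$ on $[-Q,Q]$, where $Q$ is fixed. Put
$$\theta=\tfrac12+\frac\omega{\sqrt n},\qquad W=\frac1n\sum_jx_j,\qquad\bar W=\mathbb EW.$$
Since $n\log k/k\to\infty$,
$$\bar W\to0,\qquad W-\bar W=O_{\mathbb P}\big(\sqrt k/(nY)\big)=o_{\mathbb P}(n^{-1/2}).$$

Give the first $k_1$ symbols the probabilities $x_j/n$. Give the next $k_2$ symbols probability $\theta/k_2$ each, and the last symbol probability $1-\theta-W$. This defines a distribution with probability $1-o(1)$. On the exceptional event, choose $P$ arbitrarily.

**The entropy.** Outside that event,
$$H(P)=W\log n-\frac1n\sum_jx_j\log x_j+\theta\log k_2-\theta\log\theta-(1-\theta-W)\log(1-\theta-W).$$
Given $\sigma$, the first two terms fluctuate by $O_{\mathbb P}(\sqrt k\log n/n)$. This is $o_{\mathbb P}(\varrho)$, as one sees by treating $n\le k^3$ and $n>k^3$ separately. The last two terms fluctuate by $O_{\mathbb P}(n^{-1/2})=o_{\mathbb P}(\varrho)$. Thus, for a deterministic $H_0$,
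$$H(P)=H_0-\sigma\Delta+\frac{\omega\log k_2}{\sqrt n}+o_{\mathbb P}(\varrho),\qquad\Delta=\frac{(1-\delta)\beta'k_1}{nY}.\tag{16}$$

**The information in the data.** Each of the following two modifications changes the joint law of $(\sigma,\omega,\text{counts})$ by $o(1)$ in total variation.

1. Draw the last count from $\mathrm{Poi}(n(1-\theta-\bar W))$. Its mean is about $n/2$ and changes by $o_{\mathbb P}(\sqrt n)$.
2. Then draw the first $k_1$ counts from the Poisson mixture of $\mu_+$, whatever the value of $\sigma$. By (6) and Lemma 8, the squared distance is at most $Ck\delta^{-1}e^{-Y}\to0$.

In the modified experiment, $\sigma$ is independent of $(\omega,\text{counts})$. The Fisher information about $\omega$ is
$$\frac1\theta+\frac1{1-\theta-\bar W}=4+o(1),$$
and the prior of $\omega$ has Fisher information $\pi^2/Q^2$.

The van Trees inequality [16] bounds the Bayes squared error for $\omega$ below by the reciprocal of the sum of the average Fisher information and the prior information. The Bayes risk for $-\sigma\Delta+\omega\log k_2/\sqrt n$ is therefore at least
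$$\Delta^2+\frac{\log^2k_2}{n\,(4+\pi^2/Q^2+o(1))}.$$

This target is bounded by $C_Q\varrho$, so we may clip estimators of $H-H_0$ at twice that bound. The remainder in (16) and the two modifications then cost only $o(\varrho^2)$. Since $k_1\sim k$ and $\log k_2\sim\log k$, letting $Q\to\infty$ and $\zeta\to0$ completes the proof. $\square$
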